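\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
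\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}

\begin{document}
\title[Shock formation with heat conduction]{Stable shock formation for heat-conducting gases and other hyperbolic--parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a symmetric hyperbolic--parabolic system in any number of space dimensions whose fastest hyperbolic speed is simple and genuinely nonlinear. Examples are the inviscid heat-conducting gas, nonlinear thermoelasticity and inviscid resistive magnetohydrodynamics. We prove that shocks form from an open set of smooth initial data, with no symmetry assumption. For weak short pulses we find the exact threshold. If the maximal compression rate $m$ exceeds the attenuation rate $\delta$ caused by diffusion, then a shock forms at time $\delta^{-1}\log\frac{m}{m-\delta}+o(1)$. Otherwise the lifespan tends to infinity as the pulse shortens.

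We also describe the singularity. Although diffusion acts at infinite speed, the solution and the diffusive flux are $C^\infty$ up to the blowup-time in coordinates built from an eikonal function of the hyperbolic part. Every shock with this structure is stable, whatever its amplitude and however degenerate its blowup-set.

\medskip
\noindent\textbf{Keywords}: shock formation; heat conduction; thermoelasticity; hyperbolic--parabolic systems; eikonal function; critical threshold

\noindent\textbf{Mathematics Subject Classification}: 35L67, 35M11, 35B44, 74F05, 76N10
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Heat conduction without viscosity can smooth out only weak shocks. A strong travelling wave in a conducting gas contains an \emph{isothermal jump}, across which the density is discontinuous and the temperature is not \cite{ZR}. It is harder to decide whether a singularity can arise from smooth data. Conduction damps sound waves, and it destroys the finite speed of propagation on which the usual blowup arguments rest. Dafermos and Hsiao \cite{DH} proved breakdown for a special class of one-dimensional thermoelastic materials. To our knowledge, the question has remained open for general constitutive laws, and for thermally damped waves in more than one dimension.

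Here we answer it for a general class of hyperbolic--parabolic systems. The main example is the inviscid heat-conducting gas on $\R^d$, $d\ge1$:
\begin{equation}\label{gas}
\begin{gathered}
\pa_t\varrho+\dv(\varrho v)=0,\qquad \varrho(\pa_t+v\cdot\nabla)v+\nabla P=0,\\
\varrho c_V(\pa_t+v\cdot\nabla)\vartheta+\vartheta P_\vartheta\dv v=\dv(\kappa\nabla\vartheta).
\end{gathered}
\end{equation}
The pressure $P$, the specific heat $c_V>0$ and the conductivity $\kappa>0$ are smooth functions of the density $\varrho$ and the temperature $\vartheta$, and $P_\varrho>0$. We write $x=(x^1,y)$. The following is an informal statement for the ideal gas. The general results are in Section~\ref{S:statements}.

\begin{theorem}[\textbf{Main theorem for the ideal gas, informal version}]\label{T:rough}
Let $P=\mathsf R\varrho\vartheta$, fix a state at rest $(\varrho_*,0,\vartheta_*)$, and put $\delta=\mathsf R^2\varrho_*\vartheta_*/(2\kappa(\varrho_*,\vartheta_*))$. For every nonzero $F\in C_c^\infty(\R^d)$ there are smooth data, constant outside a compact set, which describe a sound pulse with
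\[
v^1|_{t=0}=\e F(x^1/\e,y)+O(\e^2)
\]
and have the following properties. Let $m=\max(-\pa_1F)$.
\begin{enumerate}
\item If $m\le\delta$, the lifespan of the solution tends to infinity as $\e\to0$.
\item If $m>\delta$ and $\e$ is small, the solution becomes singular at a time $T_\e$, and $T_\e\to\delta^{-1}\log\frac m{m-\delta}$.
\item In case (2), $\nabla\varrho$ and $\dv v$ blow up at the rate $(T_\e-t)^{-1}$, while $\varrho$, $v$, $\vartheta$, $\nabla\vartheta$ and $\curl v$ stay bounded. The functions $\varrho,v,\vartheta,\nabla\vartheta$ are $C^\infty$ up to time $T_\e$ in coordinates adapted to the isothermal sound fronts.
\item In case (2), all sufficiently small perturbations of the data, in a Sobolev space of high order, lead to a singularity as in (3) at a nearby time.
\end{enumerate}
\end{theorem}

\begin{remark}[\textbf{Comparison with adiabatic flow}]
For the Euler equations the entropy gradient is bounded at the first singularity \cite{LS24}, so the temperature gradient blows up with $\nabla\varrho$. For \eqref{gas} the two exchange roles.
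\end{remark}

\begin{remark}[\textbf{Scope}]
We treat the fastest family of the hyperbolic part, and we stop at the first singular time. The pulses in the threshold theorem are prepared by corrections of size $O(\e^2)$, whereas the perturbations in the stability theorem need no preparation. The Sobolev index in the stability theorem may depend on the solution. We do not claim global existence when $m\le\delta$.
\end{remark}

\subsection{Ideas of the proof}

\subsubsection{Geometric coordinates and descent}
As in the work of Alinhac \cite{Al99} and Christodoulou \cite{Ch}, we use an eikonal function $u$ as a coordinate. The shock is the vanishing of the Jacobian $\mu$ of the change of variables. We let the energy of order $N$ grow like a negative power of $\inf\mu$. If the exponent does not depend on $N$, then integration in time bounds the derivatives of lower order. This is the descent scheme of \cite{Ch}. It is very short here because $\pa_t$ is one of our commutators. Alinhac's good unknown \cite{Al89} prevents a loss of derivatives.

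\subsubsection{The hyperbolic variables}
Commutation produces terms of size $N/\mu$. Each of them contains a component of the solution that crosses the level sets of $u$ transversally. For the fastest family the energy flux of these components has a sign and does not degenerate with $\mu$, so an exponential weight in $u$ absorbs the terms. This use of transversality, and of such a weight, is due to Luk and Speck \cite{LS18,LS24}; see also \cite{Sp}.

\subsubsection{The parabolic variables}
The new difficulty is the heat equation, whose flux has no sign. If $q$ is the normal derivative of the temperature $\theta$, then $\pa_u\theta=\mu q$. Hence
\[
\pa_t^Nq=\mu^{-1}\pa_u\pa_t^N\theta-N\mu^{-1}\mu_t\,\pa_t^{N-1}q+\cdots .
\]
Left alone, the second term would cost one power of $\mu$ per derivative, which is exactly what the descent gains. We remove this loss in three steps. Spatial commutators are harmless, because $|\nabla\mu|\lesssim\sqrt\mu$. Next, the heat equation can be read as an ordinary differential equation in $u$ for the flux, and this gives a trace inequality at order $N-1$. Finally, we commute with $\eta\pa_t$ for a small constant $\eta$. The bad term gains a factor $\eta$, while the trace inequality loses only $\eta^{-1/2}$.

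\subsection{Related works}

\subsubsection{Hyperbolic--parabolic systems}
The local theory is in \cite{VH,K}. Under a coupling condition, small smooth data give global solutions \cite{Sl,K}. The blowup results closest to ours are the one-dimensional theorems of Dafermos--Hsiao \cite{DH} and Hrusa--Messaoudi \cite{HM} for special thermoelastic materials, and of Wang--Chen \cite{WC} for Euler--Poisson fluids with heat diffusion. Racke \cite{R} obtained blowup in three-dimensional thermoelasticity from plane waves that are not thermally damped. Our threshold has the same form as the critical amplitude in the theory of acceleration waves \cite{CG,CC}. That theory follows a jump in the gradient of a solution that is assumed to exist. When Fourier's law is replaced by a relaxation law the system becomes hyperbolic; for one-dimensional blowup in that setting see \cite{HR,Ba,Z}.

\subsubsection{Multi-dimensional shock formation}
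After the one-dimensional theory of Lax \cite{La} and John \cite{J}, shock formation without symmetry was proved for quasilinear wave equations in \cite{Al99,Ch}, and for the Euler equations with vorticity in \cite{LS18,LS24,BSV,SV}. Recent results on small data include \cite{KWYY,ASY}. All of these works concern hyperbolic equations.

\subsubsection{Nonlocal effects}
Self-similar methods give shocks for the Burgers equation with transverse viscosity \cite{CGM} or with weak dispersion or dissipation \cite{OP}, and for the Euler--Poisson system \cite{QZ}. They rely on a particular blowup-profile. We do not need one.

\subsection{Structure of the paper}
Section~\ref{S:setup} introduces the equations and the coordinates, and Section~\ref{S:statements} states the results. The main a priori estimate is stated in Section~\ref{S:boot}. Sections~\ref{S:comm}--\ref{S:par} contain the energy estimates, and Section~\ref{S:end} completes the proofs. The pulses are constructed in Appendix~\ref{S:pulses}.

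\section{Geometric setup}\label{S:setup}

\subsection{The class of systems}
We write $D_0,D_1,\dots,D_d$ for the Cartesian derivatives in $(t,x)$, and $\nabla=(D_1,\dots,D_d)$. Repeated indices are summed over
\[
\alpha\in\{0,\dots,d\},\quad j,k\in\{1,\dots,d\},\quad a\in\{2,\dots,d\},\quad i\in\{0,2,\dots,d\}.
\]
The unknown $U=(W,\Theta)$ takes values in an open set $\mathcal O\subset\R^{n_1}\times\R^{n_2}$ that contains $0$. It solves
\begin{equation}\label{sys}
\begin{aligned}
A^\alpha(U)D_\alpha W&=f(U,\nabla\Theta),\\
B^0(U)D_0\Theta-D_j\big(B^{jk}(U)D_k\Theta\big)-Q^j(U)D_jW&=g(U,\nabla\Theta).
\end{aligned}
\end{equation}
We assume throughout:
\begin{itemize}
\item[(A1)] All coefficients are smooth, $f(0,0)=0$ and $g(0,0)=0$.
\item[(A2)] The matrices $A^\alpha$ are symmetric. The matrices $A^0$, $B^0$ and the block matrix $(B^{jk})$ are symmetric and positive definite.
\item[(A3)] The largest root $\lambda(U,\xi)$ of $\det(\xi_jA^j(U)-\lambda A^0(U))=0$ is simple at $(U,\xi)=(0,e_1)$.
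\end{itemize}
Passing to a frame that moves with the constant velocity $\nabla_\xi\lambda(0,e_1)$ preserves these assumptions. We always work in this frame. Then $\lambda(0,e_1)=0$ and $\nabla_\xi\lambda(0,e_1)=0$, and the kernel of $A^1(0)$ is spanned by a vector $r$ with
\begin{equation}\label{r}
r\cdot A^0(0)r=1,\qquad r\cdot A^j(0)r=0.
\end{equation}
Write $f=f(W,\Theta,q_1,\dots,q_d)$. The \emph{nonlinearity coefficient} and the \emph{attenuation rate} are
\begin{equation}\label{delta}
\Gamma=\lambda_W(0,e_1)\cdot r,\qquad
\delta=r\cdot f_{q_1}(B^{11})^{-1}Q^1r-r\cdot f_Wr,
\end{equation}
with all coefficients evaluated at the origin.

Let $H^\infty=\bigcap_sH^s(\R^d)$. We use the standard local theory for \eqref{sys} \cite{VH,K} in the following form. Data in $H^\infty$ with values in $\mathcal O$ have a unique maximal solution in $C^\infty([0,T);H^\infty)$. For each $k$ there is $s=s(k,d)$ such that, for any $T'<T$, smooth data close to the given data in $H^s$ have solutions on $[0,T']$ that are close in $C^k([0,T'];H^k)$.

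\subsection{Geometric coordinates}
Fix $\e\in(0,1]$. We introduce coordinates $(t,u,y)$ by $x^1=\e\phi(t,u,y)$, where $\phi$ solves the eikonal equation
\begin{equation}\label{eik}
\e\phi_t=\lambda(U,\xi),\qquad \xi=(1,-\e\nabla_y\phi).
\end{equation}
For given $U$ this is a scalar equation of first order. Where $\lambda$ is simple, the method of characteristics gives local existence, uniqueness and continuous dependence in the class $\phi-u\in H^\infty$. Put
\[
\mu=\phi_u,\qquad \xi_0=-\e\phi_t .
\]
From now on $\pa_0=\pa_t$, $\pa_u$ and $\pa_a$ denote derivatives in the coordinates $(t,u,y)$, and $\pa$ stands for any of them. Where $\mu>0$,
\begin{equation}\label{D}
\mu D_1=\e^{-1}\pa_u,\qquad \mu D_i=\mu\pa_i-\phi_i\pa_u=\mu\pa_i+\e^{-1}\xi_i\pa_u .
\end{equation}
An integral without further indication is over $\R^d$ at fixed $t$, with respect to $du\,dy$. For decaying $\chi$, \eqref{D} gives
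\begin{equation}\label{ibp}
\int\mu D_j\chi=0,\qquad \int\mu D_0\chi=\frac d{dt}\int\mu\chi .
\end{equation}

Our unknowns are $\phi$ and $V=(w,\theta,p)$, viewed as functions of $(t,u,y)$, where
\[
w=\e^{-1}W,\qquad\theta=\e^{-1}\Theta,\qquad q_j=D_j\theta,\qquad p^j=B^{jk}(U)q_k .
\]
Thus $q=b(U)p$, where $b$ is the positive definite inverse of $(B^{jk})$.

\subsection{The equations in geometric coordinates}
The system becomes
\begin{equation}\label{sys2}
A^\alpha D_\alpha w=\e^{-1}f,\qquad B^0D_0\theta-D_jp^j-Q^jD_jw=\e^{-1}g.
\end{equation}
Each of these equations has the form $\mathbf A^\alpha(U)D_\alpha V=\e^{-1}\mathbf F(\e V)$ with $\mathbf F(0)=0$. By \eqref{D}, such an equation is equivalent to
\begin{equation}\label{NH}
\mathbf NV_u=\mu\mathbf H,\qquad \mathbf N=\e^{-1}\xi_\alpha\mathbf A^\alpha,\qquad \mathbf H=\e^{-1}\mathbf F-\mathbf A^i\pa_iV .
\end{equation}
The matrix $\mathbf N$ has size $\e^{-1}$. Its derivatives, and $\mathbf H$, are bounded uniformly in $\e$ in terms of derivatives of $V$ and $\phi$. For the first equation in \eqref{sys2} we write \eqref{NH} as
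\begin{equation}\label{hyp}
\cN w_u=\mu h,\qquad \cN=\e^{-1}\xi_\alpha A^\alpha,\qquad h=\e^{-1}f-A^i\pa_iw .
\end{equation}
Let $\Pi_0$ be the orthogonal projection onto the one-dimensional kernel of $\cN$, and let $\Pi=\mathrm{Id}-\Pi_0$. Both are smooth functions of $(U,\xi)$.

\begin{lemma}[\textbf{Structure of the equations}]\label{L:structure}
Suppose that $(U,\xi)$ lies in a compact set on which $\lambda$ is simple. There is $c_0>0$, independent of $\e$, such that for all $X\in\R^{n_1}$,
\begin{equation}\label{sign}
-X\cdot\cN X\ge c_0|\Pi X|^2,\quad c_0|\Pi w_u|\le\mu|h|,\quad \Pi_0h=0,\quad \Pi_0(\pa\cN)\Pi_0=0.
\end{equation}
With $L=\pa_t+\lambda_{\xi_a}\pa_a$, we have
\begin{gather}
L\mu=\lambda_U\cdot(w,\theta)_u,\label{Lmu}\\
\theta_u=\e\mu q_1,\qquad\pa_a\theta=q_a+\e\phi_aq_1,\qquad \pa_uq_a=\xi_a\pa_uq_1+\e\mu\pa_aq_1.\label{grad}
\end{gather}
Finally, there are smooth functions $M,M^a,M',M''$ of $(\e,\e V,\xi)$ such that
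\begin{equation}\label{pu}
p_u=M(w,\theta)_u+\mu\big(M^a\pa_ap+M'\pa(w,\theta)+M''\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\lambda$ is the largest root and is simple, $\e\cN=\xi_jA^j-\lambda A^0$ is negative definite on the range of $\Pi$. Together with \eqref{hyp} and $\e\le1$, this gives the first three claims in \eqref{sign}. For the fourth, differentiate $\cN\Pi_0=0$ and multiply on the left by $\Pi_0$. Equation \eqref{Lmu} is the $u$-derivative of \eqref{eik}. The first two identities in \eqref{grad} restate $q_j=D_j\theta$, and the third follows from $\pa_u\pa_a\theta=\pa_a\pa_u\theta$. By the third identity,
\[
p^j_u=B^{jk}\xi_k\pa_uq_1+\e\mu B^{ja}\pa_aq_1+\big(B^{jk}_U\cdot(w,\theta)_u\big)\e q_k .
\]
The second equation in \eqref{sys2}, in the form \eqref{NH}, reads
\begin{equation}\label{par}
\xi_jp^j_u=\xi_0B^0\theta_u-\xi_jQ^jw_u-\e\mu\mathbf H,\qquad
\mathbf H=\e^{-1}g-B^0\theta_t+\pa_ap^a+Q^a\pa_aw .
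\end{equation}
As $\xi_j\xi_kB^{jk}$ is invertible, these two equations determine $\pa_uq_1$, and then $p_u$. This gives \eqref{pu}.
\end{proof}

\section{Assumptions on the data and the main theorems}\label{S:statements}

\subsection{Regular shocks}

\begin{definition}[\textbf{Regular shock}]\label{D:shock}
A solution $U\in C^\infty([0,T);H^\infty)$ of \eqref{sys} \emph{forms a regular shock at time $T$} if there is a solution $\phi$ of \eqref{eik}, with $\mu>0$ for $t<T$, such that:
\begin{enumerate}
\item $V$ and $\phi-u$ extend to elements of $C^\infty([0,T];H^\infty)$. On all of $[0,T]\times\R^d$ we have $U\in\mathcal O$, and $\lambda$ is simple at $(U,\xi)$.
\item The set $S=\{(u,y):\mu(T,u,y)=0\}$ is nonempty, and $\mu_t<0$ on $\{T\}\times S$.
\end{enumerate}
The shock is \emph{nondegenerate} if $S$ is a single point at which the Hessian of $\mu(T,\cdot)$ is positive definite.
\end{definition}

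The definition does not depend on $\e$, since $u$ can be rescaled.

\begin{proposition}[\textbf{Description of the singularity}]\label{P:descr}
Suppose that $U$ forms a regular shock at time $T$.
\begin{enumerate}
\item $U$, $\nabla\Theta$ and $D_0\Theta$ are bounded, and $\|\nabla W(t)\|_{L^\infty}$ is comparable to $(T-t)^{-1}$ as $t\to T$.
\item Near $\{T\}\times S$, $|D_1W|$ is comparable to $\mu^{-1}$. Outside any neighborhood of $\{T\}\times S$, all Cartesian derivatives of $U$ are bounded.
\item If the shock is nondegenerate, then $U(t)$ and $\nabla\Theta(t)$ are bounded in $C^{1/3}(\R^d)$ up to time $T$, and $W(T)\notin C^\gamma$ for $\gamma>1/3$.
\end{enumerate}
\end{proposition}

\subsection{Short pulses}

\begin{definition}[\textbf{Pulse}]\label{D:pulse}
A family of data $U_0^\e\in H^\infty$, defined for small $\e>0$, is a \emph{pulse with profile $F\in C_c^\infty(\R^d)$} if the corresponding local solutions satisfy:
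\begin{enumerate}
\item For every $k\ge0$, the functions $(z,y)\mapsto\e^{-1}D_0^k(U^\e,\nabla\Theta^\e)(0,\e z,y)$ are bounded in every $H^s$, uniformly in $\e$.
\item $\e^{-1}W^\e(0,\e z,y)\to F(z,y)r$ uniformly as $\e\to0$.
\end{enumerate}
\end{definition}

Condition (1) says that the data carry a single wave, the one that our frame follows. Pulses are bounded in $C^1$, and tend to $0$ in $L^\infty$ and in $H^s$ for $s<3/2$.

\begin{proposition}[\textbf{Existence of pulses}]\label{P:pulse}
Every $F\in C_c^\infty(\R^d)$ is the profile of a pulse that is supported in a fixed compact set and satisfies $U_0^\e=(\e F(x^1/\e,y)r,0)+O(\e^2)$.
\end{proposition}

\subsection{Statement of the main theorems}

\begin{theorem}[\textbf{Shock formation and its threshold}]\label{T:threshold}
Assume (A1)--(A3) and $\Gamma\ne0$. Let $U_0^\e$ be a pulse with profile $F\neq0$, let $T_\e$ be the lifespan of its solution, and put $m=\max(-\Gamma\pa_zF)>0$.
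\begin{enumerate}
\item If $m\le\delta$, then $T_\e\to\infty$ as $\e\to0$.
\item If $m>\delta$, then for small $\e$ the solution forms a regular shock at time $T_\e$, and
\[
\lim_{\e\to0}T_\e=T_F:=\frac1\delta\log\frac m{m-\delta}\qquad(T_F:=1/m\text{ if }\delta=0).
\]
If $-\Gamma\pa_zF$ attains its maximum at only one point, and its Hessian there is negative definite, then the shock is nondegenerate for small $\e$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\textbf{Stability of regular shocks}]\label{T:stable}
Assume (A1)--(A3), and suppose that the solution with data $\bar U_0$ forms a regular shock at time $\bar T$. There is an integer $s$ such that all data $U_0\in H^\infty$ sufficiently close to $\bar U_0$ in $H^s$ lead to a regular shock. Its time tends to $\bar T$ as $\|U_0-\bar U_0\|_{H^s}\to0$. If the original shock is nondegenerate, so are the nearby ones.
\end{theorem}

\begin{corollary}[\textbf{Three physical systems}]\label{C:phys}
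Theorems~\ref{T:threshold} and \ref{T:stable} apply to the systems below, near a constant state at rest at which the stated conditions hold. In each case there are pulses with any profile that satisfy the constraints of the system. Hence regular shocks form from a nonempty open set of admissible data.
\begin{enumerate}
\item The gas \eqref{gas}, if $\pa_\varrho(\varrho\sqrt{P_\varrho})\ne0$. Here $\delta=\vartheta P_\vartheta^2/(2\varrho\kappa)$. At a regular shock $\curl v$ is bounded, while $\dv v$ and $\nabla\varrho$ blow up.
\item Thermoelasticity, with displacement $\mathsf X$, free energy $\Psi(G,\vartheta)$, $G=\nabla\mathsf X$, and symmetric conductivity tensor $\kappa(G,\vartheta)>0$:
\[
D_0^2\mathsf X=\dv\Psi_G,\qquad-\vartheta D_0\Psi_\vartheta=\dv(\kappa\nabla\vartheta).
\]
At the state $(0,\vartheta_*)$ we assume that $\Psi_{\vartheta\vartheta}<0$, that $\Psi_{GG}$ is isotropic with Lam\'e moduli $\mu_L>0$ and $\lambda_L>-\mu_L$, and that $\pa^3\Psi/\pa(G^1_1)^3\ne0$. Here $\delta=\vartheta(\Psi_{G^1_1\vartheta})^2/(2\kappa^{11})$.
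\item Inviscid magnetohydrodynamics in $\R^3$ with constant resistivity $\nu>0$ and no heat conduction, if the adiabatic sound speed $c$ satisfies $\pa_\varrho(\varrho c)\ne0$ at fixed entropy. Here $\delta=|H_\perp|^2/(2\varrho\nu)$, where $H_\perp$ is the part of the magnetic field orthogonal to $e_1$.
\end{enumerate}
\end{corollary}

\section{The bootstrap assumptions and the main a priori estimate}\label{S:boot}

\subsection{Bootstrap assumptions}
Let $K_0\ge2$, and let $\cK$ be a compact set of pairs $(U,\xi)$ on which $\lambda$ is simple. Consider a solution of \eqref{eik} and \eqref{sys2} on $[0,T)$, where $T\le K_0$, such that:
\begin{itemize}
\item[(B1)] $V,\ \phi-u\in C^\infty([0,T);H^\infty)$, $\mu>0$, and $(U,\xi)\in\cK$.
\item[(B2)] $\|(V,\phi-u)\|_{C^2}\le K_0$. Moreover $\mu\ge1/K_0$ at $t=0$, $\mu\ge\frac12$ for $|u|\ge K_0$, and $\mu_t\le-1/K_0$ wherever $\mu\le1/K_0$.
\end{itemize}
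Here and below, $C^n$ norms are taken on $[0,T)\times\R^d$ in the coordinates $(t,u,y)$ and include time derivatives. We also put
\[
\mathbb A_k(t)=\sum_{|J|\le k}\|\pa^J(V,\phi-u)(t)\|_{L^2(du\,dy)} .
\]

\begin{theorem}[\textbf{The main a priori estimate}]\label{T:apriori}
There is an integer $n_0=n_0(K_0,\cK)\ge3$ with the following property. If $n\ge n_0$, (B1)--(B2) hold, and
\begin{equation}\label{BA}
\|(V,\phi-u)\|_{C^n}+\mathbb A_{2n}(0)\le K,
\end{equation}
then
\[
\|(V,\phi-u)\|_{C^{n+1}}+\sup_{t<T}\mathbb A_{n+d+1}(t)\le C(K_0,\cK,n,K).
\]
Neither $n_0$ nor the constant depends on $\e$, $T$ or $\inf\mu$.
\end{theorem}

Until the end of Section~\ref{SS:proofapriori} we assume (B1), (B2) and \eqref{BA} for some $n\ge3$, and we set $N=2n-2$.

\subsection{Conventions on constants}
Let $\eta\in(0,1]$, to be chosen later. We distinguish three kinds of constants:
\begin{itemize}
\item $C_0$ and $c_0$ depend only on the system, $K_0$ and $\cK$.
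\item $C_1$ may also depend on $n$ and $K$, but \textbf{not on $\eta$}.
\item $C$, and the constants in $O(\cdot)$, may also depend on $\eta$.
\end{itemize}

\subsection{The size of $\mu$}
Put $\tau(t)=\min\{1/K_0,\inf\mu(t,\cdot)\}$.

\begin{lemma}[\textbf{Estimates for $\mu$}]\label{L:mu}
The function $\tau$ is positive and $K_0$-Lipschitz, and for $\beta>0$,
\begin{equation}\label{tau}
\int_0^t\tau^{-\beta}\,dt'\le K_0^{1+\beta}+K_0\int_{\tau(t)}^1s^{-\beta}\,ds .
\end{equation}
Moreover, $|\mu_u|+|\nabla_y\mu|\le C_1\sqrt\mu$.
\end{lemma}

\begin{proof}
The first claim follows from $|\mu_t|\le K_0$ and the fact that $\mu\to1$ at infinity. Once $\mu\le1/K_0$ at a point $(u,y)$, it keeps decreasing there at a rate of at least $1/K_0$. So $\tau$ is nonincreasing, and $\tau'\le-1/K_0$ almost everywhere on $\{\tau<1/K_0\}$. This gives \eqref{tau}. The last claim is the classical inequality $|\nabla\chi|^2\le2\chi\|\nabla^2\chi\|_{L^\infty}$ for nonnegative functions on $\R^d$, applied in the variables $(u,y)$.
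\end{proof}

\subsection{Good unknowns and energies}
Let $Z=(\eta\pa_t,\pa_u,\pa_2,\dots,\pa_d)$. For a multi-index $I$ with $|I|=N$, define
\[
\psi_I=\mu^{-1}Z^I\phi,\qquad \dot V_I=(\dot w_I,\dot\theta_I,\dot p_I)=Z^IV-\psi_IV_u .
\]
We use the following nonnegative functions:
\begin{gather*}
\fw^2=\sum_{|I|=N}\big(|\dot w_I|^2+\psi_I^2\big),\qquad
\fb^2=\sum_{|I|=N}|\Pi\dot w_I|^2,\qquad
\ft^2=\sum_{|I|=N}|\dot\theta_I|^2,\\
\fq^2=\sum_{|I|=N}|Z^Ip|^2,\qquad \fp^2=\sum_{|J|=N-1}|Z^Jp|^2,\\
\fl^2=\sum_{|J|\le N-1}|\pa^J(w,\theta,\phi-u)|^2+\sum_{|J|\le N-2}|\pa^Jp|^2,\qquad
\fe=\mu(\fw+\ft+\fq)+\fp+\fl .
\end{gather*}
For a constant $\gamma>0$, to be fixed in Section~\ref{S:hyp}, let $\omega(u)$ be the Lipschitz function with $\omega=1$ for $u\le-K_0$ and $\omega'=\gamma\mathbf 1_{\{|u|<K_0\}}\omega$. The energies are
\begin{gather*}
E_w=\sum_{|I|=N}\int\omega\mu\big(\dot w_I\cdot A^0\dot w_I+\psi_I^2\big),\qquad
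E_\theta=\sum_{|I|=N}\int\mu\,\dot\theta_I\cdot B^0\dot\theta_I,\\
E_p=\frac{\eta^2}\tau\int\mu\fp^2,\qquad E_l=\frac1\tau\int\mu\fl^2,\qquad E=E_w+E_\theta+E_p+E_l .
\end{gather*}
The dissipation and the error integral are
\[
\cD=\int\mu\Big(\fq^2+\sum_{|I|=N}|\nabla\dot\theta_I|^2\Big),\qquad \cJ=\int(\fw+\ft)(\ft+\fe),
\]
where $\nabla$ is still the Cartesian gradient. Since $\mu\ge\tau$,
\begin{equation}\label{coercive}
\int\omega\fw^2\le\frac{C_0}\tau E_w,\qquad \int\fl^2\le E_l,\qquad \int\big(\mu\fw^2+\mu\ft^2+\fp^2\big)\le CE .
\end{equation}

\section{The commuted equations}\label{S:comm}

We shall apply at most $N$ derivatives to expressions in $V$, $\pa V$ and $\pa\phi$. In each resulting product, all factors but one have order at most $N/2+1=n$, so they are bounded by \eqref{BA}. For the remaining factor we use the following rules, which follow from the definitions:
\begin{equation}\label{rules}
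\begin{gathered}
\pa^Jw=O(\fw),\quad\pa^J\theta=O(\fw+\ft),\quad\pa^Jp=O(\fq)\qquad(|J|=N),\\
\pa^JV=O(\fp+\fl)\quad(|J|\le N-1),\qquad \pa^J\phi=O(\mu\fw+\fl)\quad(2\le|J|\le N).
\end{gathered}
\end{equation}
Below, $e$ ranges over the multi-indices of length one with $e\le I$, and $I_e$ is the corresponding entry of $I$.

\begin{lemma}[\textbf{Equation for the good unknown}]\label{L:comm}
For either equation in \eqref{sys2}, and $|I|=N$,
\begin{multline}\label{comm}
\mu\mathbf A^\alpha D_\alpha\dot V_I+\xi_\alpha\big(\mathbf A^\alpha_U\cdot(\dot w_I,\dot\theta_I)\big)V_u\\
=\sum_eI_e\big\{(Z^e\mu)Z^{I-e}\mathbf H-(Z^e\mathbf N)Z^{I-e}V_u\big\}+O(\fe).
\end{multline}
Moreover,
\begin{equation}\label{psi}
\mu L\psi_I=\lambda_U\cdot(\dot w_I,\dot\theta_I)+O(\fe).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cR(V,\phi)=\mathbf NV_u-\mu\mathbf H$. Denote by $\cR'$, $\mathbf N'$ and $\mathbf H'$ the linearizations at our solution. By \eqref{rules},
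\[
Z^I\mathbf N=\mathbf N'(Z^IV,Z^I\phi)+O(\fe),\qquad \mu Z^I\mathbf H=\mu\mathbf H'(Z^IV)+O(\fe).
\]
For $2\le|J|\le N-1$, the products $(Z^J\mathbf N)Z^{I-J}V_u$ and $(Z^J\mu)Z^{I-J}\mathbf H$ involve at most $N-1$ derivatives of $V$ and at most $N$ derivatives of $\phi$. They are therefore $O(\fe)$. Applying the Leibniz rule to $Z^I\cR=0$, we find that $\cR'(Z^IV,Z^I\phi)$ equals the right side of \eqref{comm}.

Now $\cR=\mu(\mathbf A^\alpha D_\alpha V-\e^{-1}\mathbf F)$. Under a relabelling $u\mapsto u+s\psi(t,u,y)$, the bracket transforms as a scalar and $\mu$ as a density in $u$. Differentiating at $s=0$ gives the identity
\[
\cR'(\psi V_u,\psi\mu)=\pa_u(\psi\cR)=0 .
\]
Taking $\psi=\psi_I$, we obtain $\cR'(Z^IV,Z^I\phi)=\cR'(\dot V_I,0)$. This is the left side of \eqref{comm}, up to a term $O(\mu|\dot V_I|)=O(\fe)$.

Finally, $Z^I$ applied to \eqref{eik} gives $L(\mu\psi_I)=\lambda_U\cdot Z^I(w,\theta)+O(\fe)$. Subtracting $\psi_I$ times \eqref{Lmu} yields \eqref{psi}.
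\end{proof}

\section{Estimates for the hyperbolic variables}\label{S:hyp}

\begin{proposition}[\textbf{Top-order hyperbolic estimate}]\label{P:hyp}
If $\gamma$ is large enough in terms of $K_0,\cK,n,K,\eta$, then
\begin{equation}\label{Ew}
E_w'\le C_0\tau^{-1}E_w+C\cJ .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: The commutator terms}
We claim that
\begin{equation}\label{null}
|\dot w_I\cdot Z^{I-e}h|+|\dot w_I\cdot(Z^e\cN)Z^{I-e}w_u|\le C\fw(\fb+\fe).
\end{equation}
By \eqref{rules}, $Z^{I-e}h=O(\fw+\fe)$. Applying $Z^{I-e}$ to $\Pi_0h=0$ gives the better bound $\Pi_0Z^{I-e}h=O(\fe)$. Splitting $\dot w_I=\Pi\dot w_I+\Pi_0\dot w_I$, we obtain the estimate for the first term.

For the second term, write $Z^{I-e}w_u=Z^{I'}w=\dot w_{I'}+\psi_{I'}w_u$, where $|I'|=N$. This is $O(\fw)$. By \eqref{sign}, its image under $\Pi$ is $O(\fb+\mu\fw)$. Since $\Pi_0(Z^e\cN)\Pi_0=0$, every nonzero contribution contains either $\Pi\dot w_I$ or $\Pi Z^{I'}w$. This proves \eqref{null}.

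\step{Step 2: The energy inequality}
We have $\mu A^\alpha D_\alpha=\mu A^i\pa_i+\cN\pa_u$ and $|\pa_i(\mu A^i)+\pa_u\cN|\le C_0$. The second term on the left of \eqref{comm}, and the first term on the right of \eqref{psi}, are bounded by $C_0(|\dot w_I|+|\dot\theta_I|)$. They involve only the index $I$, so summing over $I$ does not enlarge $C_0$.

Multiply \eqref{comm} by $2\omega\dot w_I$ and \eqref{psi} by $2\omega\psi_I$, integrate, and sum over $I$. The derivative of the weight contributes $-\int\omega'\dot w_I\cdot\cN\dot w_I$ to the left side. By \eqref{sign} and \eqref{null},
\[
E_w'+c_0\gamma\int_{|u|\le K_0}\omega\fb^2\le C_0\int\omega\fw^2+C\int\omega\fw\fb+C\int\omega\fw(\ft+\fe),
\]
with constants independent of $\gamma$. Now use $C\fw\fb\le\fw^2+C^2\fb^2$ and fix $\gamma=C^2/c_0$. On $\{|u|\le K_0\}$ the term in $\fb^2$ is absorbed by the left side. Elsewhere $\fb^2\le2\mu\fw^2\le2\fw\fe$. With $\gamma$ fixed we have $\omega\le C$, and \eqref{Ew} follows from \eqref{coercive}.
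\end{proof}

\section{Estimates for the parabolic variables}\label{S:par}

\subsection{The top-order estimate}

\begin{proposition}[\textbf{Top-order parabolic estimate}]\label{P:par}
We have
\begin{equation}\label{Etheta}
E_\theta'+c_0\cD\le C_1\frac{\eta^2}\tau\int_{|u|\le K_0}\fp^2+\frac C\tau E_l+CE+C\cJ .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G$ denote a function of the form
\[
\mathcal G=\mu^{-1}(C_1\eta\fp+C\fl)+C\big(\mu^{-1/2}\fp+\fw+\ft\big).
\]
By \eqref{coercive}, and since $\mu\ge\frac12$ for $|u|\ge K_0$, the integral $\int\mu\mathcal G^2$ is bounded by the first three terms on the right of \eqref{Etheta}. Lemma~\ref{L:mu} and the factor $\eta$ in the definition of $Z$ give
\begin{equation}\label{Zmu}
|Z^e\mu|\le C_1(\eta+\sqrt\mu).
\end{equation}

\step{Step 1: The gradient of $\dot\theta_I$}
Write $[Z^I;\chi_1,\chi_2]=Z^I(\chi_1\chi_2)-\chi_1Z^I\chi_2-\chi_2Z^I\chi_1$. By \eqref{grad}, $\dot\theta_I=Z^I\theta-\e q_1Z^I\phi$. Differentiating this and using \eqref{grad} again, we get
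\begin{align*}
D_1\dot\theta_I&=Z^Iq_1-\psi_I\pa_uq_1+\mu^{-1}[Z^I;\mu,q_1],\\
\pa_a\dot\theta_I&=Z^Iq_a+\e\phi_aZ^Iq_1-\e\mu\psi_I\pa_aq_1+\e[Z^I;\phi_a,q_1].
\end{align*}
The last bracket is $O(\mu\fw+\fp+\fl)$. In the first bracket, the only terms with $N-1$ derivatives of $p$ carry a factor $Z^e\mu$. So \eqref{Zmu} gives
\[
|[Z^I;\mu,q_1]|\le C_1(\eta+\sqrt\mu)\fp+C(\mu\fw+\fl).
\]
Also $D_a=\pa_a-\e\phi_aD_1$ and $Z^Iq=bZ^Ip+O(\fw+\ft+\fp+\fl)$. Hence
\[
|\nabla\dot\theta_I-bZ^Ip|\le\mathcal G .
\]
As $b$ is positive definite and $\dot p_I^j+Q^j\dot w_I=Z^Ip^j+O(\fw)$, it follows that
\begin{equation}\label{diss}
D_j\dot\theta_I\cdot(\dot p^j_I+Q^j\dot w_I)\ge c_0\big(|Z^Ip|^2+|\nabla\dot\theta_I|^2\big)-C_0\mathcal G^2 .
\end{equation}

\step{Step 2: The energy inequality}
Apply Lemma~\ref{L:comm} to the second equation in \eqref{sys2}. Here $\mathbf H$ is given by \eqref{par}. In $\mathbf N$, the coefficient of $p^1$ is constant and the coefficient of $p^a$ is $\phi_a$. Therefore
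\begin{multline*}
\mu\big(B^0D_0\dot\theta_I-D_j\dot p_I^j-Q^jD_j\dot w_I\big)\\
=\sum_eI_e\big\{(Z^e\mu)\pa_a-(Z^e\phi_a)\pa_u\big\}Z^{I-e}p^a+O(\fw+\ft+\fe).
\end{multline*}
Multiply by $\dot\theta_I$ and integrate. The functions $\mu D_0B^0$ and $\mu D_jQ^j$ are bounded. By \eqref{ibp}, the left side therefore gives
\[
\frac12\frac d{dt}\int\mu\dot\theta_I\cdot B^0\dot\theta_I+\int\mu D_j\dot\theta_I\cdot(\dot p^j_I+Q^j\dot w_I)+O(\cJ).
\]
The last term on the right side contributes $O(\cJ)$. The vector field in braces is divergence free, because $\pa_a\mu=\pa_u\phi_a$, so we may move it onto $\dot\theta_I$. We have $|\pa_a\dot\theta_I|\le C_0|\nabla\dot\theta_I|$ and $|\pa_u\dot\theta_I|\le\mu|\nabla\dot\theta_I|$. By \eqref{Zmu}, the resulting integral is at most
\[
C_1\int(\eta+\sqrt\mu)\fp|\nabla\dot\theta_I|\le\int\mu\mathcal G|\nabla\dot\theta_I| .
\]
We conclude with \eqref{diss}, Young's inequality and summation over $I$.
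\end{proof}

\subsection{A trace inequality for the flux}
The first term on the right of \eqref{Etheta} is at most $C_1\tau^{-1}E_p$. That bound is too weak, since $C_1$ depends on $N$. The next lemma gains a factor $\eta$.

\begin{lemma}[\textbf{Trace inequality}]\label{L:trace}
We have
\[
\frac{\eta^2}\tau\int_{|u|\le K_0}\fp^2\le\tau^{-1/2}\big(C_1\eta E_p^{1/2}+CE_l^{1/2}\big)\cD^{1/2}+C\tau^{-1}E_l+C\tau^{-1/2}E .
\]
\end{lemma}

\begin{proof}
Let $\tilde p$ be the array with entries $Z^Jp-MZ^J(w,\theta)$, $|J|=N-1$, where $M$ is the matrix in \eqref{pu}. Then $\big||\tilde p|-\fp\big|\le C\fl$.

Apply $Z^J$ to \eqref{pu}. The only term with $N$ derivatives of $(w,\theta)$ and no factor $\mu$ is $M\pa_uZ^J(w,\theta)$, and it cancels in $\pa_u\tilde p$. The only term on the right with $N$ derivatives of $p$ is $\mu M^a\pa_aZ^Jp$. Equation \eqref{pu} contains no time derivative of $p$. So every derivative of $p$ that occurs has the form $Z^{J'}p$, with a coefficient bounded independently of $\eta$. By \eqref{rules},
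\[
|\pa_u\tilde p|\le C_1(|\tilde p|+\mu\fq)+C\big(\mu(\fw+\ft)+\fl\big).
\]
Thus $\big|\pa_u|\tilde p|^2\big|\le C_1|\tilde p|^2+\mathcal H$, where
\[
\mathcal H=C_1\mu\fq|\tilde p|+C\mu(\fw+\ft)|\tilde p|+C\fl^2 .
\]
Fix $(t,y)$. For $|u|\le K_0$ and $u'\in[K_0,K_0+1]$, Gr\"onwall's inequality gives
\[
|\tilde p(u)|^2\le C_1\Big(|\tilde p(u')|^2+\int_\R\mathcal H\,du\Big).
\]
Integrate in $u$, $u'$ and $y$, and recall that $\mu\ge\frac12$ at $u'$. We obtain
\[
\int_{|u|\le K_0}\fp^2\le C_1\int\big(\mu|\tilde p|^2+\mathcal H\big)+CE_l .
\]
Finally, $\|\sqrt\mu\,\tilde p\|_{L^2}\le\tau^{1/2}(\eta^{-1}E_p^{1/2}+CE_l^{1/2})$. The lemma follows from the Cauchy--Schwarz inequality and \eqref{coercive}.
\end{proof}

\subsection{The lower-order energies and the error integral}

\begin{lemma}[\textbf{The remaining terms}]\label{L:rest}
For almost every $t$,
\begin{gather}
E_p'\le C_0\tau^{-1}E_p+2\tau^{-1/2}E_p^{1/2}\cD^{1/2},\qquad E_l'\le C_0\tau^{-1}E_l+C\tau^{-1/2}E,\label{Elow}\\
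\cJ\le C\big(\tau^{-1/2}E+\tau^{-1/2}E^{3/4}\cD^{1/4}+E^{1/2}\cD^{1/2}\big).\label{J}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\pa_t(\mu/\tau)|\le C_0\tau^{-1}(\mu/\tau)$. Also $\eta|\pa_t\fp^2|\le2\fp\fq$ and $|\pa_t\fl^2|\le C\fl(\fw+\ft+\fp+\fl)$. These bounds and the Cauchy--Schwarz inequality give \eqref{Elow}.

At fixed $(t,y)$,
\[
\sup_u|\dot\theta_I|^2\le2\int|\dot\theta_I||\pa_u\dot\theta_I|\,du\le2\int\mu|\dot\theta_I||D_1\dot\theta_I|\,du .
\]
Using this on $\{|u|\le K_0\}$, and $\mu\ge\frac12$ elsewhere, we get $\int\ft^2\le C(E+E^{1/2}\cD^{1/2})$. By \eqref{coercive}, $\|\fw+\ft\|_{L^2}\le C\tau^{-1/2}E^{1/2}$ and $\|\fp+\fl\|_{L^2}\le CE^{1/2}$. The terms of $\cJ$ with a factor $\mu$ are at most $C(E+E^{1/2}\cD^{1/2})$. This proves \eqref{J}.
\end{proof}

\section{Proofs of the main results}\label{S:end}

\subsection{Proof of the a priori estimate}\label{SS:proofapriori}

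\begin{proof}[Proof of Theorem~\ref{T:apriori}]
\step{Step 1: The top order}
Insert Lemma~\ref{L:trace} into \eqref{Etheta}. The term $\tau^{-1/2}E_p^{1/2}\cD^{1/2}$ then has a coefficient $C_1\eta$. Fix $\eta$ so that this coefficient is at most $1$, and then fix $\gamma$ as in Proposition~\ref{P:hyp}. Add \eqref{Ew} and the first inequality in \eqref{Elow}, use \eqref{J}, and absorb all occurrences of $\cD$ by Young's inequality. The result is
\[
(E_w+E_\theta+E_p)'\le C_0\tau^{-1}(E_w+E_p)+\Lambda\tau^{-1}E_l+C\tau^{-2/3}E,
\]
where $\Lambda\ge1$ is a constant of type $C$. By the second inequality in \eqref{Elow}, the quantity $\mathbb E=E_w+E_\theta+E_p+\Lambda E_l$ satisfies
\[
\mathbb E'\le\big(C_0\tau^{-1}+C\tau^{-2/3}\big)\mathbb E .
\]
By \eqref{BA} and (B2), $\mathbb E(0)\le C$. Gr\"onwall's inequality and \eqref{tau} give $\mathbb E\le C\tau^{1-2M_*}$, where the integer $M_*\ge1$ depends only on $K_0$ and $\cK$.

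\step{Step 2: Descent}
By \eqref{coercive}, $\mathbb A_{N-1}\le C\tau^{1/2-M_*}$. Since $\pa^J$ includes time derivatives,
\[
\mathbb A_{k-1}(t)\le\mathbb A_{k-1}(0)+\int_0^t\mathbb A_k\,dt' .
\]
Using this and \eqref{tau} $M_*$ times, we find $\mathbb A_{N-1-M_*}\le C$. Set $n_0=M_*+d+4$. For $n\ge n_0$ we have $N-1-M_*\ge n+d+1$, and Sobolev embedding gives the $C^{n+1}$ bound.
\end{proof}

\subsection{A continuation principle}
A \emph{reference pair} on $[0,T_1]$ is a pair $(\bar V,\bar\phi)$ with $\bar V,\bar\phi-u\in C^\infty([0,T_1];H^\infty)$, such that $\bar\mu=\bar\phi_u$ is positive at $t=0$ and $\bar\mu_t<0$ wherever $\bar\mu\le0$. It need not solve any equation. Since $\bar\mu\to1$ at infinity, compactness gives $\beta_0>0$ and $K_0\ge\max\{2,T_1\}$ such that every pair within $\beta_0$ of $(\bar V,\bar\phi)$ in $C^2$ satisfies (B2). In both applications below, all such pairs will also have $(U,\xi)$ in a fixed admissible set $\cK$.

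Fix $n=n_0(K_0,\cK)$. For a solution $(V,\phi)$, put
\[
\Delta(t)=\sum_{|J|\le n}\|\pa^J(V-\bar V,\phi-\bar\phi)(t)\|_{L^\infty}.
\]
Suppose that $\Delta(0)<\beta_0$. Let $T^\flat$ be the supremum of the times $T\le T_1$ such that $U$ and $\phi$ exist on $[0,T)$ with $\mu>0$ and $\Delta\le\beta_0$. The local theory gives $T^\flat>0$.

\begin{lemma}[\textbf{Continuation}]\label{L:cont}
The functions $V$ and $\phi-u$ extend to $C^\infty([0,T^\flat];H^\infty)$. Each $\sup_t\mathbb A_k(t)$ is bounded in terms of the reference pair, $\cK$, $k$ and finitely many of the numbers $\mathbb A_l(0)$. If $\Delta(T^\flat)<\beta_0$, then either $U$ forms a regular shock at time $T^\flat$, or $T^\flat=T_1$ and $\mu(T_1,\cdot)>0$.
\end{lemma}

\begin{proof}
The first two claims follow by applying Theorem~\ref{T:apriori} with $n,n+1,n+2,\dots$ in turn. If $\mu(T^\flat,\cdot)$ has a zero, then Definition~\ref{D:shock} holds by (B2). If it has none, then it is bounded below, and $U(T^\flat)\in H^\infty$ in Cartesian coordinates. The local theory then continues $U$ and $\phi$ beyond $T^\flat$. Since $\Delta(T^\flat)<\beta_0$, this contradicts the definition of $T^\flat$ unless $T^\flat=T_1$.
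\end{proof}

We shall also use an elementary fact.
\begin{itemize}
\item[(F)] Suppose that a function $\bar\chi\ge0$ tends to $1$ at infinity and has a single zero, at which its Hessian is positive definite. If $\chi\ge0$ has a zero and is close enough to $\bar\chi$ in $C^2$, then that zero is unique and the Hessian of $\chi$ is positive definite there.
\end{itemize}
Indeed, all zeros of $\chi$ lie in a small ball on which $\chi$ is uniformly convex.

\subsection{Proof of the stability theorem}

\begin{proof}[Proof of Theorem~\ref{T:stable}]
Take $\e=1$, and let $(\bar V,\bar\phi)$ be the given solution. Extend it smoothly to $[0,T_1]$, with $T_1>\bar T$. If $T_1$ is close to $\bar T$, this is a reference pair, and for small $\beta_0$ all nearby pairs have $(U,\xi)$ in a compact set on which $\lambda$ is simple.

Solve \eqref{eik} for the perturbed solution with $\phi(0)=\bar\phi(0)$. Choose $s$ large in terms of $n$ and $d$. On a small $H^s$-neighborhood of $\bar U_0$, the equations then show that $\mathbb A_{2n}(0)$ is bounded and $\Delta(0)<\beta_0$. By Theorem~\ref{T:apriori}, the $C^{n+1}$ norm of $(V,\phi-u)$ on $[0,T^\flat]$ is bounded uniformly on this neighborhood.

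Let $\zeta>0$ be small. The constants that follow do not depend on $\zeta$. By continuous dependence, if $U_0$ is close enough to $\bar U_0$ in $H^s$, then $T^\flat>\bar T-\zeta$ and $\Delta\le\zeta$ on $[0,\bar T-\zeta]$. At a zero of $\bar\mu(\bar T,\cdot)$ we then have $\mu(\bar T-\zeta)\le C\zeta$. By (B2), this forces $T^\flat\le\bar T+C\zeta<T_1$. The $C^{n+1}$ bound now gives $\Delta\le C\zeta<\beta_0$ on all of $[0,T^\flat]$.

By Lemma~\ref{L:cont}, a regular shock forms at time $T^\flat=\bar T+O(\zeta)$. Moreover $\mu(T^\flat,\cdot)-\bar\mu(\bar T,\cdot)=O(\zeta)$ in $C^2$, so (F) gives the last assertion.
\end{proof}

\subsection{Proof of the threshold theorem}

\begin{proof}[Proof of Theorem~\ref{T:threshold}]
\step{Step 1: The reference pair}
Let $\sigma(t)=\int_0^te^{-\delta t'}dt'$ and $\bar\sa=e^{-\delta t}F(u,y)$. Put
\[
\bar w=\bar\sa r,\quad\bar\theta=0,\quad\bar p^j=-\bar\sa\,B^{j1}(B^{11})^{-1}Q^1r,\quad\bar\phi=u+\Gamma\sigma(t)F,
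\]
with the matrices evaluated at the origin. Then $\bar\mu=1+\Gamma\sigma F_u$ and
\begin{equation}\label{minmu}
\min\bar\mu(t,\cdot)=1-m\sigma(t).
\end{equation}
Where $\bar\mu\le0$ we have $\Gamma F_u<0$, and hence $\bar\mu_t<0$. So this is a reference pair on any interval $[0,T_1]$. For small $\e$, all nearby pairs have $(U,\xi)$ close to $(0,e_1)$.

We solve \eqref{eik} with $\phi(0)=u$. Since $\lambda(0,e_1)=0$, the right side of $\phi_t=\e^{-1}\lambda$ is a function of $(w,\theta,\nabla_y\phi)$ that vanishes at the origin and is smooth uniformly in $\e$. By Definition~\ref{D:pulse}(1) and the chain rule, every $\mathbb A_l(0)$ is therefore bounded uniformly in $\e$.

\step{Step 2: The limit $\e\to0$}
Consider a set of times on which every $\mathbb A_k$ is bounded uniformly in $\e$. On this set $U$, $\xi_0$ and $\xi_a$ are $O(\e)$. Let $\chi$ be any of the functions
\[
A^1(0)w,\qquad\theta,\qquad q_a,\qquad p^1+Q^1(0)w .
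\]
By \eqref{hyp}, \eqref{grad} and \eqref{par}, $\|\pa^J\pa_u\chi\|_{L^2}\le C_J\e$ for all $J$. Also $\|\pa^J\chi\|_{L^2}\le C_J$. We now use
\[
\sup_u\|\pa^J\chi\|^2_{L^2_y}\le2\|\pa^J\chi\|_{L^2}\|\pa^J\pa_u\chi\|_{L^2}
\]
and Sobolev embedding in $y$. This shows that $\chi=O(\sqrt\e)$, where in this step $O(\cdot)$ refers to the sup norm of each derivative, time derivatives included. With $\sa=r\cdot A^0(0)w$, we deduce that
\[
w=\sa r+O(\sqrt\e),\qquad \theta,\,q_a=O(\sqrt\e),\qquad q_1=-\sa(B^{11})^{-1}Q^1r+O(\sqrt\e).
\]
The identity $\Pi_0h=0$ implies $r\cdot h=O(\e)$. Insert the last display into this relation and into \eqref{eik}. By \eqref{r}, \eqref{delta} and $\nabla_\xi\lambda(0,e_1)=0$,
\begin{equation}\label{limit}
\sa_t=-\delta\sa+O(\sqrt\e),\qquad\phi_t=\Gamma\sa+O(\sqrt\e).
\end{equation}
By Definition~\ref{D:pulse} and interpolation, $\sa(0)\to F$ in every $C^k(\R^d)$.

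We apply this argument twice. On the set $\{t=0\}$ it gives $\Delta(0)\to0$, so $T^\flat$ is defined for small $\e$. By Lemma~\ref{L:cont}, it then applies on $[0,T^\flat]$. Integrating \eqref{limit}, we find that
\[
\sup_{[0,T^\flat]}\Delta\to0\qquad\text{as }\e\to0 .
\]

\step{Step 3: Conclusion}
If $m\le\delta$, then \eqref{minmu} is positive for all $t$. For small $\e$, $\mu$ is therefore positive on $[0,T^\flat]$, and Lemma~\ref{L:cont} gives $T^\flat=T_1$. Since $T_1$ is arbitrary, $T_\e\to\infty$.

If $m>\delta$, then $m\sigma(T_F)=1$. Take $T_1=T_F+1$. As \eqref{minmu} is negative at $T_1$, the second alternative in Lemma~\ref{L:cont} is impossible for small $\e$. So a regular shock forms at time $T^\flat$, and $T^\flat=T_\e$ by Proposition~\ref{P:descr}, proved below. From $\min\mu(T^\flat,\cdot)=0$ we get $m\sigma(T^\flat)\to1$, that is, $T^\flat\to T_F$. Finally, $\mu(T^\flat,\cdot)\to1+\Gamma F_u/m$ in $C^2$, and (F) gives the last assertion.
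\end{proof}

\subsection{Description of the singularity}

\begin{proof}[Proof of Proposition~\ref{P:descr}]
Take $\e=1$. The functions $U$, $\nabla\Theta=q$ and $D_0\Theta=\theta_t-\phi_tq_1$ are bounded. By \eqref{D} and \eqref{sign},
\begin{equation}\label{DW}
D_jW=\mu^{-1}\xi_j\Pi_0w_u+O(1).
\end{equation}
The function $\mu(T,\cdot)$ attains its minimum on $S$, so $\nabla_y\mu=0$ there. Also $\theta_u=\mu q_1=0$ there. Hence \eqref{Lmu} gives $\lambda_W\cdot w_u=\mu_t<0$ on $\{T\}\times S$, and $|w_u|$ is bounded below near this compact set. Together with \eqref{D}, this proves (2).

For $(u,y)$ near $S$ and $t$ near $T$ we have
\begin{equation}\label{lower}
\mu(t,u,y)\ge\mu(T,u,y)+c(T-t),
\end{equation}
while elsewhere $\mu\ge c$. On $S$ we have $\mu\le C(T-t)$. So $\inf\mu(t,\cdot)$ is comparable to $T-t$, which completes the proof of (1).

Suppose that the shock is nondegenerate, with $S=\{(u_*,y_*)\}$. By \eqref{lower}, $\mu\ge c\min\{1,|u-u_*|^2\}$. Consequently
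\[
|\phi(t,u,y)-\phi(t,u',y)|\ge c\min\{|u-u'|,|u-u'|^3\}.
\]
Since $\nabla_y\phi$ is bounded, $u$ is locally $C^{1/3}$ as a function of $x$, uniformly up to time $T$. As $U$ and $q$ are bounded and Lipschitz in $(u,y)$, they are bounded in $C^{1/3}$. On the line $t=T$, $y=y_*$, we have $\phi(u)-\phi(u_*)=O(|u-u_*|^3)$ and $w_u(u_*)\neq0$. So the exponent cannot be improved.
\end{proof}

\subsection{The physical systems}

\begin{proof}[Proof of Corollary~\ref{C:phys}]
We subtract the constant state and check (A1)--(A3). In all three cases $f_W(0,0)=0$. The constraints are treated in Remark~\ref{R:constraints}.

(1) Take $W=(\varrho,v)$ and $\Theta=\vartheta$, and multiply the mass equation by $P_\varrho/\varrho$. This gives \eqref{sys} with
\[
A^0=\mathrm{diag}(P_\varrho/\varrho,\varrho\,\mathrm{Id}),\quad f=(0,-P_\vartheta\nabla\vartheta),\quad B^{jk}=\kappa\delta^{jk},\quad Q^jD_jW=-\vartheta P_\vartheta\dv v .
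\]
With $c=\sqrt{P_\varrho}$, the largest speed is $\lambda=v\cdot\xi+c|\xi|$, and it is simple. We have $r=(\varrho/c,e_1)/\sqrt{2\varrho}$ and $\Gamma=(1+\varrho c_\varrho/c)/\sqrt{2\varrho}$, and \eqref{delta} gives the stated $\delta$. The kernel of $\cN$ is spanned by $(\varrho/c,\xi/|\xi|)$. So \eqref{DW} shows that $\curl v$ is bounded, and that $|\dv v|$ and $|\nabla\varrho|$ are comparable to $\mu^{-1}$ near $\{T\}\times S$. For the ideal gas $c_\varrho=0$. Taking the profile $\sqrt{2\varrho_*}\,F$, we obtain Theorem~\ref{T:rough}.

(2) Take $W=(G,v)$, with $v=D_0\mathsf X$, and $\Theta=\vartheta$. Let $\mathsf S$ be the sum of $\Psi_{GG}$ and the symmetric matrix of the quadratic form $\mu_L((\tr G)^2-\tr G^2)$. At the background, the quadratic form of $\mathsf S$ is $\mu_L|G|^2+(\lambda_L+\mu_L)(\tr G)^2$, so $\mathsf S$ is positive definite nearby. When $G$ is a gradient, the added matrix does not contribute to the momentum equation. The mechanical equations therefore take the symmetric form
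\[
\mathsf S(D_0G-\nabla v)=0,\qquad D_0v^l-\mathsf S^{jk}_{ll'}D_jG^{l'}_k=\Psi_{G^l_j\vartheta}D_j\vartheta,
\]
and they preserve the constraint $\curl G=0$. In the heat equation, $B^0=-\vartheta\Psi_{\vartheta\vartheta}$ and $Q^jD_jW=\vartheta\Psi_{G^l_j\vartheta}D_jv^l$. At the background, the largest speed in the direction $e_1$ is $c_L=\sqrt{\lambda_L+2\mu_L}$, and it is simple. The nonzero components of $r$ are $v^1=1/\sqrt2$ and $G^1_1=-1/(\sqrt2c_L)$. So $\Gamma$ is a nonzero multiple of $\pa^3\Psi/\pa(G^1_1)^3$, and \eqref{delta} gives the stated $\delta$.

(3) Let $W$ consist of the pressure, the velocity and the entropy, with $A^0=\mathrm{diag}((\varrho c^2)^{-1},\varrho\,\mathrm{Id},1)$, and let $\Theta=H$. The Lorentz force $(\curl H)\times H$ and the Ohmic heating are part of $f$. We write the induction equation as
\[
D_0H-\nu\nabla^2H=H\cdot\nabla v-H\dv v-v\cdot\nabla H .
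\]
Then $\dv H$ solves $D_0\chi+\dv(\chi v)=\nu\nabla^2\chi$, so the constraint $\dv H=0$ is preserved. Again $\lambda=v\cdot\xi+c|\xi|$, and $\Gamma$ is as in (1). The velocity part of $r$ is $e_1/\sqrt{2\varrho}$. Both $Q^1r$ and the transpose of $r\cdot f_{q_1}$ equal $-H_\perp/\sqrt{2\varrho}$, which gives $\delta$.
\end{proof}

\appendix
\section{Construction of pulses}\label{S:pulses}

We use a formal expansion of the kind familiar from nonlinear geometric optics; compare \cite{AR}. Only its Taylor series at $t=0$ is needed.

\begin{proof}[Proof of Proposition~\ref{P:pulse}]
\step{Step 1: A formal solution}
Let $z=x^1/\e$, and let $F$ be supported in $\{|z|<R,\ |y|<R\}$. Let $\cP_k$ be the space of formal power series in $t$ whose coefficients are smooth functions of $(z,y)$ with two properties. They vanish if $z\ge R$ or $|y|\ge R$. For $z\le-R$ they are polynomials in $z$ of degree at most $k$, which means zero if $k<0$. For $k\ge-1$, the operator $\pa_z^{-1}=-\int_z^\infty$ maps $\cP_k$ to $\cP_{k+1}$. We seek a formal solution
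\begin{equation}\label{series}
W=\sum_{k\ge0}\e^{k+1}W_k,\qquad\Theta=\sum_{k\ge0}\e^{k+2}\Theta_k,\qquad W_k\in\cP_{k-1},\quad\Theta_k\in\cP_k .
\end{equation}
For $z\le-R$, the degree conditions say that $U$ is $\e^2$ times a formal power series in $(\e,x^1,t)$. This property is preserved by Cartesian derivatives, by products, and by composition with smooth functions that vanish at the origin. So for any series \eqref{series}, the residuals $\sum_{k\ge0}\e^k\cR_k$ and $\sum_{k\ge0}\e^k\cS_k$ of the two equations in \eqref{sys} have $\cR_k,\cS_k\in\cP_{k-2}$. With the matrices evaluated at the origin,
\[
\cR_k=A^1\pa_zW_k+\tilde\cR_k,\qquad\cS_k=-\pa_z\big(B^{11}\pa_z\Theta_k+Q^1W_k\big)+\tilde\cS_k .
\]
Here $\tilde\cR_k,\tilde\cS_k\in\cP_{k-2}$ depend only on the terms of index less than $k$, and they vanish for $k=0$.

Suppose that those terms have been chosen and that $r\cdot\tilde\cR_k=0$. The range of $A^1$ is $r^\perp$, so we can solve $\cR_k=0$ and then $\cS_k=0$ in the required classes by applying $\pa_z^{-1}$. For any $\sa_k\in\cP_{k-1}$, we remain free to add $\sa_kr$ to $W_k$ and $-(\pa_z^{-1}\sa_k)(B^{11})^{-1}Q^1r$ to $\Theta_k$. First-order perturbation of the eigenvalue gives $\Gamma=r\cdot(A^1_W\cdot r)r$. By \eqref{r} and \eqref{delta}, the condition $r\cdot\tilde\cR_{k+1}=0$ therefore reads
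\begin{align*}
D_0\sa_0+\delta\sa_0+\Gamma\sa_0\pa_z\sa_0&=0&&(k=0),\\
D_0\sa_k+\delta\sa_k+\Gamma\pa_z(\sa_0\sa_k)&=\text{a known element of }\cP_{k-1}&&(k\ge1).
\end{align*}
We solve these equations by recursion on the powers of $t$, with $\sa_0|_{t=0}=F$ and $\sa_k|_{t=0}=0$ for $k\ge1$. This completes the induction.

\step{Step 2: Summation}
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and put
\[
U_0^\e=\sum_{k\ge0}\chi(L_k\e)\chi(L_kx^1)\big(\e^{k+1}W_k,\e^{k+2}\Theta_k\big)\big|_{t=0}.
\]
As in Borel's lemma, if $L_k\to\infty$ fast enough, then:
\begin{itemize}
\item For $z\le-R$, $U_0^\e$ is $\e^2$ times a smooth, compactly supported function of $(\e,x)$.
\item For $|z|\le R+1$, the series \eqref{series} at $t=0$ is an asymptotic expansion of $U^\e_0$ in the $C^\infty$ topology in $(z,y)$.
\item For $z\ge R$, $U_0^\e=0$.
\end{itemize}
This gives the support property, the stated form of $U_0^\e$, and Definition~\ref{D:pulse}(2).

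By \eqref{sys}, $D_0^kU^\e|_{t=0}$ is a polynomial in the spatial derivatives of $U_0^\e$, with coefficients that are smooth functions of $(U_0^\e,\nabla\Theta_0^\e)$, and it vanishes for zero data. For $|z|\le R+1$, it therefore has the same asymptotic expansion as the $k$-th time derivative of the formal solution. So $\e^{-1}D_0^k(U^\e,\nabla\Theta^\e)$ is bounded there with all its $(z,y)$-derivatives. For $z\le-R$, these functions are $O(\e)$ and are supported in a set of $dz\,dy$-measure $O(\e^{-1})$. This proves Definition~\ref{D:pulse}(1).
\end{proof}

\begin{remark}[\textbf{Constraints}]\label{R:constraints}
In thermoelasticity, written in the moving frame, the formal solution satisfies $(D_0-c_LD_1)\curl G=0$. The lowest nonzero coefficient of $\curl G$ in powers of $\e$ would thus be independent of $z$ and zero for $z\ge R$. Hence $\curl G=0$, and $G=\nabla\mathsf X$ with $\mathsf X^l=\e\pa_z^{-1}G^l_1$. The series $\mathsf X$ has the same form as $\Theta$ in \eqref{series}. In Step~2 we sum $\mathsf X$ in place of $G$ and then take the gradient. The three listed properties are unchanged.

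In magnetohydrodynamics, the lowest nonzero coefficient of $\dv H$ would be annihilated by $\pa_z^2$. So $\dv H=0$ formally. If $H_*$ is the background field, put $\mathsf Y^a=\e\pa_z^{-1}(H^a-H^a_*)$. Then $H^a-H^a_*=D_1\mathsf Y^a$ and $H^1-H^1_*=-D_a\mathsf Y^a$. We sum the series $\mathsf Y^a$ and define $H$ by these formulas. The resulting data are exactly divergence free.
\end{remark}

\end{document}
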